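# Edit Distance in Polynomial Time and Polylogarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The edit distance of two strings of length $m$ can be computed in polynomial time by dynamic programming, or in $O(\log^2 m)$ bits of work space by Savitch's method. The best published algorithms that keep the time polynomial use $m/2^{\Theta(\sqrt{\log m})}$ bits.

We give a deterministic algorithm that computes the exact edit distance in polynomial time and $\log^{O(1)}m$ bits simultaneously. The same bounds hold for longest common subsequence, longest increasing subsequence, and dynamic time warping with polynomially bounded integer costs. They follow from an algorithm for min-plus products of Monge matrices.

The algorithm recomputes approximate distances instead of storing them. To keep its recursion tree polynomial, we take an approach resembling the one that Bille et al. use for random access to grammar-compressed strings: skip the shared parts of paths, and price each remaining step by a ratio, so that the prices telescope.

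## 1 Introduction

Many measures of similarity between two sequences are distances in a grid. The standard algorithm fills the grid row by row and remembers one row [10, 15]. If the input is read-only, that row accounts for nearly all of the memory. Savitch's recursion [13] avoids it by trying every midpoint of the path, but takes time $m^{O(\log m)}$.

We ask whether the time of the first algorithm can be combined with polylogarithmic space. The input is read-only, the output is write-only, and space is the number of work bits. The class of problems solvable deterministically in polynomial time and polylogarithmic space at once is called $\mathsf{SC}$.

We study a more general problem. A *Monge graph* has layers $0,\dots,L$, each a copy of $\{1,\dots,n\}$. Every vertex has an edge to every vertex of the next layer. The weights are integers in $[0,W]$, and between consecutive layers they satisfy
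$$\omega(x,y)+\omega(x',y')\le \omega(x,y')+\omega(x',y)\qquad\text{for }x\le x',\ y\le y'.$$
Its distances are the entries of a min-plus product of Monge matrices.

### Our Results

**Theorem 1.** *For input sequences of length at most $m$, each of the following can be computed exactly by a deterministic algorithm in time $m^{O(1)}$ and space $\log^{O(1)}m$:*

1. *the edit distance and an optimal alignment;*
2. *a longest common subsequence;*
3. *a longest increasing subsequence;*
4. *the dynamic time warping distance, if the costs are nonnegative integers bounded by $m^{O(1)}$ and computable in logarithmic space.*

The corresponding decision problems are therefore in $\mathsf{SC}$. We derive Theorem 1 from the following result.

**Theorem 2.** *The distance between two vertices of a Monge graph can be computed deterministically in time $N^{O(1)}$ and space $O(\log^{18}N)$, where $N=2nLW$ and $L,W\ge1$.*

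*Remark.* We have not optimized the exponents, and the algorithm is not practical. Its time is polynomial in $W$, not in $\log W$.

### Related Work

**Edit distance and longest common subsequence.** Barnes, Buss, Ruzzo and Schieber [3] solve reachability in $v$-vertex directed graphs in polynomial time and $v/2^{\Theta(\sqrt{\log v})}$ space. Kiyomi, Horiyama and Otachi [11] obtain polynomial time and $m/2^{\Theta(\sqrt{\log m})}$ space on the alignment grid. Chmel, Dudeja, Koucký, Mertz and Rajgopal [8] recently matched this bound with catalytic memory and logarithmic ordinary memory. Space $m^\epsilon$ is known for approximation [7]. We know of no published exact polynomial-time algorithm with space $O(m^{1-\epsilon})$.

**Longest increasing subsequence and reachability.** Kiyomi, Ono, Otachi, Schweitzer and Tarui [12] compute a longest increasing subsequence in polynomial time and $O(\sqrt m\log m)$ bits. Chakraborty and Tewari [6] decide reachability in layered planar graphs with $v$ vertices in polynomial time and $O(v^\epsilon)$ space.

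**Techniques.** Monge matrices are a classical tool for alignment [2], and divide and conquer on their monotone minima is standard [1]. Discarding vertices by adding forward and backward estimates appears in Carrillo and Lipman [5]. Guiding a fine computation by a coarse one is the scaling method [9]. Our portals resemble those of planar distance oracles [14].

Our method has parallels in the work of Bille, Landau, Raman, Sadakane, Satti and Weimann [4]. They search the tree obtained by unfolding a grammar. A weighted ancestor query jumps over a shared heavy path. A biased search that narrows a weight $A$ to a weight $B$ costs $O(\log(A/B))$, so the costs along a root-to-leaf path telescope. We use analogues of both steps, although we need none of their theorems.

### Overview

A recursion that remembers no results unfolds a dynamic program into a tree. We must keep that tree small. Each of our calls estimates one distance to a given additive precision. Apart from calls at coarser precision, it works only in the *hull* of the nearly shortest paths. Section 2 develops the properties of hulls.

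Distances from one source to many targets may all depend on the same difficult prefix. Section 3 introduces *fans*, which skip such a prefix by searching for the layer where the paths separate. This is our counterpart of the weighted ancestor search.

Section 4 cuts a call into logarithmically many strips. Coarse fans determine how the strips fit together. Fine fans inside the strips then improve the precision in one sweep. Every recursive call is on a much smaller scale or at a much coarser precision, so the depth is $O(\log N/\log\log N)$.

Section 5 counts the calls. At one precision, their hulls overlap little. Passing from precision $E$ to a coarser precision $S$ costs a factor $(S/E)^2$, up to polylogarithmic terms. The logarithms of these factors telescope, as in biased search. Section 6 applies the result to sequences.

## 2 Nearly Shortest Paths in Monge Graphs

Logarithms are binary. Let $\kappa$ be the least power of two with $\kappa\ge2^{10}\log N$. The graph has at most $N$ vertices, and every path costs at most $U=LW$. Vertices of one layer are compared as numbers, with smaller meaning further left.

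For paths $\pi,\pi'$ over the same layers, let $\pi\vee\pi'$ and $\pi\wedge\pi'$ be their layerwise maximum and minimum. The Monge inequality gives
$$\operatorname{cost}(\pi\vee\pi')+\operatorname{cost}(\pi\wedge\pi')\le\operatorname{cost}(\pi)+\operatorname{cost}(\pi').\tag{1}$$
Hence the distance $d$ between any two distinct layers is also Monge:
$$d(x,y)+d(x',y')\le d(x,y')+d(x',y)\qquad(x\le x',\ y\le y').\tag{2}$$

### Tightness and Hulls

A *pair* is $e=(u,z)$, where $u=z$ or $u$ is on an earlier layer than $z$. An *$e$-path* is a path from $u$ to $z$, and its *slack* is its cost minus $d(u,z)$. A pair $(x,y)$ is *$s$-tight* for $e$ if
$$d(u,x)+d(x,y)+d(y,z)\le d(u,z)+s.$$
A vertex $v$ is $s$-tight if $(v,v)$ is. Tightness adds: if $e''$ is $s$-tight for $e'$ and $e'$ is $t$-tight for $e$, then $e''$ is $(s+t)$-tight for $e$.

The *hull* $H_s(e)$ contains, on each layer, all vertices between the leftmost and the rightmost $s$-tight vertex. Its vertices need not all be tight.

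Pairs on the same two layers are ordered coordinatewise. A *chain* is a totally ordered family of such pairs, with repetitions allowed.

**Lemma 1.**

(a) *If $e\le e'$, then on every layer each end of $H_s(e)$ is at most the corresponding end of $H_s(e')$.*

(b) *If $e'$ is $t$-tight for $e$, then $H_s(e')\subseteq H_{s+t}(e)$.*

(c) *If both ends of $e'$ lie in $H_t(e)$, then $H_s(e')\subseteq H_{s+2t}(e)$.*

*Proof.* We treat right ends; left ends are symmetric. For (a), let $\pi$ be an $e$-path of slack at most $s$ and $\gamma$ a shortest $e'$-path. By (1), $\pi\vee\gamma$ is an $e'$-path of slack at most $s$. Part (b) holds because tightness adds.

For (c), the maximum of two $e$-paths gives an $e$-path $\gamma$ of slack at most $2t$ that passes at or to the right of both ends of $e'$. Let $\gamma'$ be its part over the layers of $e'$, and let $\pi$ be an $e'$-path of slack at most $s$. Then $\pi\wedge\gamma'$ is an $e'$-path. By (1), replacing $\gamma'$ by $\pi\vee\gamma'$ adds at most $s$ to the cost of $\gamma$. ∎

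### Apexes

Let $I=[y_1,y_2]$ be an interval of one layer. A vertex is an *$s$-apex* for $(x,I)$ if it is $s$-tight for $(x,y)$ for every $y\in I$.

**Lemma 2.**

(a) *A vertex that is $s$-tight for $(x,y_1)$ and $(x,y_2)$ is an $s$-apex for $(x,I)$.*

(b) *If $p_1\ge p_2$ are on one layer and $p_i$ is $s$-tight for $(x,y_i)$, then $p_1$ is a $2s$-apex for $(x,I)$.*

(c) *If a layer contains an $s$-apex for $(x,I)$, then so does every layer between it and $x$.*

(d) *If $w$ and $v$ are $s$-apexes for $(x,I)$ and $v$ is on a later layer than $w$, then the layer of $v$ contains a $2s$-apex for $(w,I)$.*

(e) *If $(u,z)$ is $s$-tight for $(x,z')$ and $y\in H_t(u,z)$, then $u$ is $(s+t)$-tight for $(x,y)$.*

*Proof.* Write $\sigma(x,v,y)=d(x,v)+d(v,y)-d(x,y)\ge0$. In (a), (b) and (d), if the vertices in question lie on the layer of $I$, then $|I|=1$ and the claim is trivial. We exclude that case.

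(a) Let $v$ be the vertex and $y\in I$. Let a shortest path from $x$ to $y$ meet the layer of $v$ at $p$. If $p\le v$, then (2) gives $\sigma(x,v,y)+\sigma(x,p,y_1)\le\sigma(x,v,y_1)\le s$. If $p\ge v$, use $y_2$ instead.

(b) By (2), $\sigma(x,p_1,y_2)+\sigma(x,p_2,y_1)\le2s$. Apply (a).

(c) Take a vertex on a shortest path from $x$ to the apex.

(d) Put $\varphi(p)=d(p,y_1)-d(p,y_2)$. By (2), $\varphi$ is nondecreasing on each layer. Moreover,
$$\sigma(a,p,y_1)-\sigma(a,p,y_2)=\varphi(p)-\varphi(a).$$
Taking $a=x$ shows that $|\varphi(v)-\varphi(w)|\le2s$. By (1), there are shortest paths from $w$ to $y_1,y_2$ that meet the layer of $v$ at vertices $p_1\le p_2$.

If $v\le p_1$, then $\sigma(w,p_1,y_2)=\varphi(w)-\varphi(p_1)\le2s$, so $p_1$ is the required apex by (a). If $v\ge p_2$, use $p_2$.

Otherwise $p_1<v<p_2$. The vertex $w$ is $s$-tight for $(x,p_1)$ and $(x,p_2)$, and hence for $(x,v)$ by (a). Thus $\sigma(w,v,y)\le\sigma(x,w,v)+\sigma(x,v,y)\le2s$ for all $y\in I$.

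(e) Let $y^-\le y\le y^+$ be $t$-tight for $(u,z)$. Each of $y^-,y^+$ follows $u$ on an $(x,z')$-path of slack at most $s+t$. So $u$ is $(s+t)$-tight for $(x,y^-)$ and $(x,y^+)$. Apply (a). ∎

### Changing the Precision

Along a chain, the overlap of hulls grows only linearly with the slack.

**Lemma 3.** *Fix a chain, a layer $\ell$, and $S\ge s>0$. If every vertex of layer $\ell$ lies in $H_s(e)$ for at most $Q$ members $e$, then every vertex of that layer lies in $H_S(e)$ for at most $4QS/s$ members.*

*Proof.* Let the chain be $e_1\le e_2\le\cdots$. By (1), each $e_i$ has a leftmost shortest path $\gamma_i$, and $\gamma_1\le\gamma_2\le\cdots$.

Fix $v$ on layer $\ell$. Consider the members with $v\in H_S(e_i)$ and $\gamma_i(\ell)\le v$. Let $\sigma_i\in[0,S]$ be the least slack of an $e_i$-path that passes at or to the right of $v$, and let $\pi_i$ attain it.

For two such members $i<j$, the $e_j$-path $\pi_i\vee\gamma_j$ has slack at least $\sigma_j$. By (1), the $e_i$-path $\pi_i\wedge\gamma_j$ has slack at most $\sigma_i-\sigma_j$. It passes through $\gamma_j(\ell)$. If $\sigma_i-\sigma_j\le s$, Lemma 1(a) places $\gamma_j(\ell)$ in $H_s(e_k)$ for all $i\le k\le j$.

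Thus $\sigma_i$ drops by more than $s$ whenever we advance by $Q$ members. There are at most $Q\lceil S/s\rceil\le2QS/s$ such members. The case $\gamma_i(\ell)\ge v$ is symmetric. ∎

**Lemma 4.** *Fix $x$, a vertex $v$ on layer $\ell$, and $S\ge s>0$. Consider disjoint intervals $I$ of one layer such that layer $\ell$ has no $s$-apex for any $(x,I)$. At most $9S/s$ of them contain a vertex $y$ with $v\in H_S(x,y)$.*

*Proof.* By Lemma 2(b), for each interval $[y_1,y_2]$ the hull $H_{s/2}(x,y_1)$ is strictly left of $H_{s/2}(x,y_2)$ on layer $\ell$. By Lemma 1(a), the hulls of the left ends of the intervals are therefore disjoint on that layer. By Lemma 3, at most $8S/s$ left ends $y$ have $v\in H_S(x,y)$.

The set of all $y$ with this property is an interval, by Lemma 1(a). At most one of our intervals meets it without having its left end in it. ∎

## 3 Fans: Skipping the Shared Part of Many Paths

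Our recursive procedure is $\mathrm{Solve}(u,z,\ell,\varepsilon)$. Here $(u,z)$ is a pair, $\ell$ is a layer in its range, and the *precision* $\varepsilon$ is a power of two, possibly below 1. It returns

- an integer estimate in $[d(u,z),\,d(u,z)+\varepsilon]$, and
- a *window*: an interval of layer $\ell$ that contains all $\varepsilon$-tight vertices of that layer and whose two ends are $\kappa\varepsilon$-tight.

We implement Solve in Section 4. Here we use it to scan the distances from one vertex to an interval.

### A Test for Apexes

For $I=[y_1,y_2]$, the procedure $\mathrm{Test}(w,I,\ell,s)$ calls $\mathrm{Solve}(w,y_1,\ell,s)$ and $\mathrm{Solve}(w,y_2,\ell,s)$. It *succeeds* if the right end $p$ of the first window is at least the left end of the second.

On success, $p$ is a $2\kappa s$-apex for $(w,I)$ by Lemma 2(b). On failure, layer $\ell$ has no $s$-apex, since such a vertex would be in both windows. In particular, the test succeeds if $|I|=1$ or if $\ell$ is the layer of $w$.

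### A Description of the Fan

A *fan* has a root $x$, an interval $Y$ on a later layer, an error $\eta$, and a *cap* layer $c$ with $\operatorname{layer}(x)<c\le\operatorname{layer}(Y)$. Put $\delta=\eta/\kappa^2$. The fan runs $\mathrm{Visit}(Y,x,\operatorname{layer}(x),0)$.

In $\mathrm{Visit}(I,w,g,D)$, the vertex $w$ is the current apex, $g$ is a goal layer, and $D$ estimates $d(x,w)$. All arguments are passed by value.

1. Run $\mathrm{Test}(w,I,g,\delta)$. If it fails, go to step 4.
2. Let $p$ be the vertex found. Add the estimate of $\mathrm{Solve}(w,p,g,\delta)$ to $D$, and set $w:=p$. If $g=c$, output $(I,w,D)$ and return.
3. If $\mathrm{Test}(w,I,c,2\eta)$ succeeds, set $g:=c$. Otherwise use binary search to find $g\in[\operatorname{layer}(w),c)$ such that this test succeeds on layer $g$ and fails on layer $g+1$.
4. Visit the left half of $I$ and then the right half. If $|I|=1$, visit $I$ once more instead.

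The binary search maintains one successful and one failing layer, so it needs no monotonicity.

The two thresholds serve different purposes. Moving the apex introduces error, and we move it only at the small threshold $\delta$. We choose the goal at the large threshold $2\eta$. The separation beyond the goal therefore exceeds all the error accumulated so far.

### The Overlap of the Calls

We give each call to Solve a *base pair*. A call on $(w,y_i)$ has base $(x,y_i)$. The call in step 2 has base $(x,y_1)$. A layer or vertex is *inside* a call if it lies strictly between the two end layers of the call's own pair. Put $P=\kappa^9$.

**Lemma 5.** *Apart from its calls, a fan uses $O(\kappa^2)$ bits and $N^{O(1)}$ time. It has the following properties.*

(a) *The output intervals partition $Y$ from left to right. In each output $(I,t,D)$, the vertex $t$ is an $\eta$-apex for $(x,I)$ on layer $c$, and $d(x,t)\le D\le d(x,t)+\eta$.*

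(b) *For each $v$ on a layer from $c$ to $\operatorname{layer}(Y)$, at most $P$ output intervals contain a vertex $y$ with $v\in H_{2\eta}(x,y)$.*

(c) *Each call has precision $\eta/\kappa^2$ or $2\eta$, and its pair is $\eta$-tight for its base. The bases form a chain. For each $v$, at most $\kappa P$ calls have $v$ inside them and in the $2\eta$-hull of their base.*

*Proof.* View the visits as nodes of a tree. A singleton passes step 1, and either it or its child produces an output. The tree therefore has at most $\lceil\log n\rceil+2\le\kappa/256$ levels. Each node makes at most $\kappa$ calls. This gives the resource bounds.

Each move of the apex adds at most $2\kappa\delta$ to the slack of the path through the successive apexes to any $y\in I$. It adds at most $\delta$ of estimation error to $D$. The total is below $\eta$. This proves (a) and the tightness in (c).

Call a node a *head* if it passes step 1. The root is a head. The *phase* of a head consists of the nodes whose nearest proper ancestor among the heads is that head.

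We claim that a phase has at most $\kappa^4$ nodes. Let its head have interval $I$ and pass on the values $w,g$. By step 3, layer $g$ has a $4\kappa\eta$-apex $v$ for $(w,I)$. A node of the phase that fails step 1 has no $\delta$-apex on that layer. Lemma 4, applied to $w$ and $v$, allows at most $9\cdot4\kappa\eta/\delta=36\kappa^3$ failing nodes per level. Every node of the phase is a child of the head or of a failing node. The claim follows.

Now fix $v$ on a layer $\ell$. Call a node *active* if the apex passed to it lies before layer $\ell$ and its interval contains some $y$ with $v\in H_{2\eta}(x,y)$. Every output counted in (b) and every call counted in (c) belongs to an active node. It suffices to show that there are at most $P$ active nodes.

Consider an active node that is neither the root nor in the root's phase. It lies in the phase of a head $A$, and $A$ lies in the phase of a head $B$. Let $B$ have interval $I$ and pass on $w,g$. The apex passed on by $A$ is on layer $g$, so $g<\ell$. Also $g<c$, since $A$ has children.

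Thus the test of $B$ failed on layer $g+1$. By Lemma 2(c), layer $\ell$ has no $2\eta$-apex for $(w,I)$. Since $w$ is an $\eta$-apex for $(x,I)$, Lemma 2(d) shows that layer $\ell$ has no $\eta$-apex for $(x,I)$.

By Lemma 4, there are at most 18 such heads $B$ per level. Each accounts for at most $\kappa^8$ nodes. The number of active nodes is at most $1+\kappa^4+18\kappa^9/256\le P$. ∎

If the cap is the layer of $Y$, the output intervals are singletons. The fan then lists estimates of $d(x,y)$ for all $y\in Y$ in increasing order. We call this a *scan*.

Reversing the order of the layers preserves the Monge property, so we also have backward fans and scans. A fan can be suspended after an output and resumed later. A suspended fan has no pending call to Solve.

## 4 From Coarse to Fine Distances

We now implement $\mathrm{Solve}(u,z,\ell,\varepsilon)$. Write $e=(u,z)$. If $\ell$ is an end layer of $e$, the window is the corresponding end vertex.

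There are two base cases. If no layer is inside the call, we return the exact distance. Otherwise, if $\varepsilon\ge U$, we return the estimate $U$, and the window on an inside layer is the whole layer.

The *scale* of a call is the largest $j$ such that a multiple of $\kappa^j$ is inside it. It is $-1$ if no layer is inside. The inside multiples of $\kappa^j$ are the *cut layers*. Together with the two end layers they form a sequence
$$\ell_0<\ell_1<\dots<\ell_k,\qquad 2\le k\le\kappa.$$
Consecutive layers of this sequence bound a *strip*. Any call within one strip has smaller scale. Put
$$\rho=\kappa^3\varepsilon,\qquad \eta=\varepsilon/\kappa^2.$$

### Coarse Windows

For each cut layer $\ell_i$ we compute an interval $Y_i$, starting with the whole layer. Let $\theta$ run down through the powers of two, from the first one that is at least $\max(U,\rho)$ to $\rho$.

In round $\theta$, scan the current interval forward from $u$ and backward from $z$, both with error $\theta$, and add the two estimates at each vertex. One pass finds the minimum sum. A second pass finds the extreme vertices whose sum is within $3\theta$ of it. They are the ends of the new interval.

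By induction, the new interval contains every $\theta$-tight vertex, and its ends are $5\theta$-tight. In particular, the interval scanned in round $\theta$ lies in $H_{10\theta}(e)$. At the end, $Y_i\subseteq H_{5\rho}(e)$, and $Y_i$ contains all $\varepsilon$-tight vertices of its layer.

### The Sweep

For each cut layer $\ell_i$ we build a stream of values $D_i(y)\ge d(u,y)$, for $y\in Y_i$ in increasing order. The stream $D_1$ is a scan from $u$ with error $\eta$. The following stage turns $D_i$ into $D_{i+1}$, for $i+1<k$, reading $D_i$ only once.

**Groups.** Run a backward fan with root $z$, interval $Y_i$, error $\rho$ and cap $\ell_{i+1}$. It outputs intervals $X_1<\dots<X_M$, which we call *groups*, with apexes $t_1,\dots,t_M$. On all layers from $\ell_i$ to $\ell_{i+1}$,
$$H_{2\rho}(x,z)\text{ is strictly left of }H_{2\rho}(x',z)\quad\text{if }x\in X_j,\ x'\in X_{j'},\ j'\ge j+P.\tag{3}$$
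Otherwise, Lemma 1(a) would put one vertex in the hulls of $P+1$ groups, contrary to Lemma 5(b).

Put $\tau_r=t_{rP}$ for $1\le rP\le M$. These vertices increase by (3). Put $\tau_0=-\infty$, and $\tau_r=+\infty$ for $rP>M$. The *cells* are $C_r=Y_{i+1}\cap(\tau_r,\tau_{r+1}]$, for $0\le r\le M/P$.

**Portals.** For each group $X_j$, scan it backward from $t_j$ with error $\eta$, while reading $D_i$. Let $f(x)$ be $D_i(x)$ plus the estimate of $d(x,t_j)$. The *class* of $x$ is $\lfloor f(x)/\eta\rfloor$.

Keep the leftmost and rightmost vertex of each class that exceeds the smallest class in the group by at most $2\kappa^5$. These vertices are the *portals* of the group, and we store their values $D_i$. There are $O(\kappa^5)$ of them. One pass finds them, by discarding classes as the running minimum decreases.

**Output.** Process the cells from left to right. For $C_r$, take all portals $x$ of the groups $X_j$ with
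$$(r-1)P<j<(r+2)P.\tag{4}$$
From each of them scan $C_r$ with error $\eta$, advancing the scans together. Let $D_{i+1}(y)$ be the minimum of $D_i(x)$ plus the estimate of $d(x,y)$.

We call the minimizing portal the *witness* of $y$. For $D_1$ the witness is $u$. Groups are generated as they are needed, and at most $3P$ of them are stored at a time.

**Lemma 6.** *Let $\pi$ be an $e$-path of slack at most $\varepsilon$. Let it meet cut layer $\ell_i$ at $\pi_i$, and let $c_i$ be its cost up to that vertex. Then $D_i(\pi_i)\le c_i+3i\eta$.*

*Proof.* This holds for $i=1$. For the inductive step, put $x=\pi_i\in X_j$, $y=\pi_{i+1}\in C_r$ and $t=t_j$.

We have $y\in H_{2\rho}(x,z)$. By (3), $j\le(r-1)P$ would give $y<\tau_r$, and $j\ge(r+2)P$ would give $y>\tau_{r+1}$. So $j$ satisfies (4).

Since $t$ is $\rho$-tight for $(x,z)$,
$$c_i+d(x,t)\le c_i+d(x,z)-d(t,z)+\rho\le d(u,t)+\varepsilon+\rho.$$
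By induction, $f(x)\le d(u,t)+2\rho$. Every value of $f$ in the group is at least $d(u,t)$. As $2\rho/\eta=2\kappa^5$, the class of $x$ is kept.

Let $x'$ be the rightmost vertex of this class if $y\ge t$, and the leftmost otherwise. In both cases (2) gives
$$d(x',y)-d(x,y)\le d(x',t)-d(x,t).$$
Equality of the classes gives $D_i(x')+d(x',t)\le D_i(x)+d(x,t)+2\eta$. Adding these inequalities and the error of the scan from $x'$ yields $D_{i+1}(y)\le D_i(x)+d(x,y)+3\eta$. ∎

### Answering the Call

The mirror image of the sweep gives streams $D'_i(y)\ge d(y,z)$. On a cut layer, run both sweeps and put $F=D_i+D_i'$. By Lemma 6, applied to a shortest path through $y$,
$$F(y)\le d(u,y)+d(y,z)+\varepsilon\qquad\text{for every $\varepsilon$-tight }y.$$
So $\min F$, on any cut layer, is a valid distance estimate.

In a second pass, find the extreme vertices with $F(y)\le\min F+2\varepsilon$. All $\varepsilon$-tight vertices of the layer lie between them. Each extreme vertex is $3\varepsilon$-tight, and so is the pair it forms with its witness from either sweep. If $\ell$ is a cut layer, this gives the window.

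Suppose that $\ell$ is strictly inside a strip. For each cut layer bounding that strip, take the right extreme vertex and pair it with its witness across the strip. Let $e^+$ be the coordinatewise maximum of these one or two pairs. By (1), $e^+$ is $6\varepsilon$-tight for $e$. Define $e^-$ symmetrically.

Every $e$-path of slack at most $\varepsilon$ crosses the strip in a pair between $e^-$ and $e^+$. Call Solve on $e^-$ and on $e^+$ with the same $\ell$ and $\varepsilon$. Return the left end of the first window and the right end of the second. By Lemma 1(a), this interval contains every $\varepsilon$-tight vertex of layer $\ell$.

By induction, the ends of a window at scale $j$ are $6(j+1)\varepsilon$-tight. Since $j\le\log_\kappa L$, this is at most $\kappa\varepsilon$, as required.

### Depth and Space

Calls made for coarse windows and groups have precision at least $\rho/\kappa^2=\kappa\varepsilon$, and their scale does not increase. All other calls have smaller scale and precision at least $\varepsilon/\kappa^4$.

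Hence $\log_\kappa\varepsilon-5\cdot\text{scale}$ increases by at least 1 with every recursive call. It is below $\log_\kappa U$ outside the base cases. The recursion therefore terminates, and the arguments above prove its correctness by induction.

To compute an exact distance, we call Solve with $\varepsilon=1/2$. The depth is at most
$$6\log_\kappa N+2\le\kappa.\tag{5}$$
All precisions lie between $(\kappa L)^{-4}/2$ and $2\kappa^3U$, so all numbers have $O(\log N)$ bits.

A call holds at most $2\kappa$ stages. Each stage holds $O(P\kappa^5)$ portals and suspended fans, of $O(\kappa^2)$ bits each. Only one recursive call is pending at a time. We have shown the following.

**Lemma 7.** *Solve computes exact distances in $O(\kappa^{18})$ bits. Each call takes $N^{O(1)}$ time apart from its recursive calls.*

## 5 The Size of the Recursion Tree

It remains to show that there are only $N^{O(1)}$ calls. A call may have polynomially many children, so the depth bound does not suffice.

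We treat different nodes of the recursion tree as different calls, even if their arguments agree. For a call $p$, we write $\varepsilon_p$ for its precision and $H_s(p)$ for the hull of its pair. Let $\beta(p)$ be its base pair. For the calls on $e^-$ and $e^+$, the base is the call's own pair. All constants in exponents below are absolute.

### The Children of One Call

Each end of $\beta(p)$ is either an end of the parent's pair or lies on a cut layer of the parent. In the first case we *mark* it with $*$, and in the second with the number of its layer. At most one end is marked $*$. The *signature* of $p$ consists of $\varepsilon_p$ and the two marks.

Suppose each call of a family has been assigned a pair. A member *$s$-covers* $v$ if $v$ is inside the call and lies in the $s$-hull of the assigned pair.

**Lemma 8.** *Let $q$ be a call.*

(a) *The pair of every child $p$ is $\kappa^8\varepsilon_p$-tight for $\beta(p)$, and both ends of $\beta(p)$ lie in $H_{\kappa^8\varepsilon_p}(q)$.*

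(b) *Assign to each child its base. The children with a given signature, of precision $E$, can be partitioned into $\kappa^{O(1)}$ chains. In each chain, every vertex is $E$-covered at most $\kappa P$ times.*

*Proof.* We use the notation of Section 4 for $q$.

(a) Tightness follows from Lemma 5(c). In round $\theta$ of the coarse windows, the ends of the bases lie in $H_{10\theta}(q)$, and $\varepsilon_p\ge\theta/\kappa^2$.

For all other children, $\varepsilon_p\ge\varepsilon/\kappa^4$. An end of such a base is an end of $q$, a vertex of some $Y_i$, an end of $e^\pm$, or the apex of a group. By Lemma 1(c), all of these lie in $H_{11\rho}(q)$. Finally, $11\rho\le\kappa^8\varepsilon_p$.

(b) The calls on $e^\pm$ form chains of their own. There are $\kappa^{O(1)}$ fans for coarse windows, groups and first strips. Each gives one chain by Lemma 5(c). There are $O(\kappa)$ executions of stages, so it remains to treat the scans of one stage.

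Give index $r$ to the scans of the cell $C_r$, and to the scans of the groups $X_j$ with $rP<j\le(r+1)P$. There are $\kappa^{O(1)}$ scans of each index. Let $e_r=(x_r,\tau_r)$, where $x_r$ is the first vertex of $X_{rP}$.

Let $b,b'$ be bases from scans with indices $r$ and $r'\ge r+4$. By (3) and (4),
$$b\le e_{r+2}\le e_{r'-1}\le b'.$$
Lemma 1(b) gives $H_\rho(e_a)\subseteq H_{2\rho}(x_a,z)$ for every $a$. So $H_\rho(b)$ and $H_\rho(b')$ are disjoint, by (3) and Lemma 1(a).

Number the scans of each index, and put together the scans that have the same number and the same index modulo 4. Their bases form a chain. Their calls have precision at most $\rho$, so the calls of at most one of these scans cover a given vertex. Lemma 5(c) completes the proof. ∎

### Anchors and Sheaves

Lemma 3 requires pairs on common layers, while calls can start and end on arbitrary layers. We therefore extend their pairs.

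Fix a call $q$. The *anchor* $\alpha_q(q)$ is the pair of $q$. For a proper descendant $p$ with parent $p'$, obtain $\alpha_q(p)$ from $\beta(p)$ by replacing an end marked $*$ with the corresponding end of $\alpha_q(p')$.

A *history* $h$ is a nonempty sequence of signatures, and $E(h)$ is its largest precision. Let $\operatorname{Desc}(q,h)$ be the set of descendants reached from $q$ through that sequence of signatures. Their anchors lie on the same two layers.

**Lemma 9.** *Let $p\in\operatorname{Desc}(q,h)$, $E\ge E(h)$ and $T=\kappa^{10}E$. The pair of $p$ is $T$-tight for $\alpha_q(p)$, and both ends of $\alpha_q(p)$ lie in $H_T(q)$.*

*Proof.* Put $\lambda=\kappa^8E$. By Lemmas 8(a) and 1(b,c), a call $p'$ that is $i$ steps along the history satisfies $H_s(p')\subseteq H_{s+3i\lambda}(q)$. Each end of the anchor is an end of $q$ or of a base along the way. By (5), it lies in $H_{3\kappa\lambda}(q)\subseteq H_T(q)$.

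We show by induction that the pair after $i$ steps is $2i\lambda$-tight for its anchor. If the base has no mark $*$, it is the anchor, and Lemma 8(a) suffices. Otherwise Lemma 2(e), or its mirror image, shows that the base is $(2(i-1)\lambda+\lambda)$-tight for the anchor. The pair is $\lambda$-tight for the base. ∎

A *sheaf at level $E$*, relative to $q$, is a subset of some $\operatorname{Desc}(q,h)$ with two properties. Its anchors form a chain, and with these anchors every vertex is $E$-covered at most $\kappa$ times.

**Lemma 10.** *Suppose the anchors of a subset of $\operatorname{Desc}(q,h)$ form a chain, and every vertex is $E$-covered at most $Q$ times. For $S\ge E$, the subset can be partitioned into $\lceil4QS/E\rceil^2$ sheaves at level $S$.*

*Proof.* Put $a=\lceil4QS/E\rceil$. For each layer, apply Lemma 3 to the members that have this layer inside. Every vertex is $S$-covered at most $a$ times.

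Color the members independently and uniformly with $a^2$ colors. For a fixed vertex, the probability that $\kappa+1$ of its covering members have one color is at most
$$\binom{a}{\kappa+1}a^{-2\kappa}\le\frac1{(\kappa+1)!}<\frac1N.$$
Some coloring therefore works for all vertices. ∎

The coloring is used only in the analysis. The next lemma joins sheaves of equal level.

**Lemma 11.** *Let $E\ge E(h_1),E(h_2)$. Let $\mathcal A\subseteq\operatorname{Desc}(q,h_1)$ be a sheaf at level $E$ relative to $q$. For each $p\in\mathcal A$, let $\mathcal B_p\subseteq\operatorname{Desc}(p,h_2)$ be a sheaf at level $E$ relative to $p$. Then $\bigcup_p\mathcal B_p$ can be partitioned into $\kappa^{O(1)}$ sheaves at level $E$ relative to $q$.*

*Proof.* Discard those $p$ for which $\mathcal B_p$ is empty. Put $T=\kappa^{10}E$ and $Q=20\kappa^{11}$. By Lemma 3, in each of the given sheaves every vertex is $5T$-covered at most $Q$ times.

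For $r\in\mathcal B_p$, call an end of $\alpha_p(r)$ *inherited* if all marks of $h_2$ on that side are $*$. At most one end is inherited. It is then an end of $p$, and $\alpha_q(r)$ has the corresponding end of $\alpha_q(p)$ in its place. An end that is not inherited is the same in both anchors. It lies inside $p$, on a layer determined by $h_2$.

By Lemmas 9 and 1(b), both ends of $\alpha_q(r)$ lie in $H_{2T}(\alpha_q(p))$. Lemma 1(c) gives
$$H_E(\alpha_q(r))\subseteq H_{5T}(\alpha_q(p)).\tag{6}$$

*Overlap.* Fix $v$, and count the calls $r$ that $E$-cover $v$ relative to $q$. By (6), they come from at most $Q$ calls $p$. We show that each $p$ contributes at most $Q$. This is clear if no end is inherited.

Otherwise assume, by symmetry, that the left end is inherited. Write $\alpha_p(r)=(u,y_r)$ and $\alpha_q(r)=(x,y_r)$. Let $I$ be the smallest interval containing the vertices $y_r$ of the contributing calls.

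By Lemmas 9 and 2(e,a), the vertex $u$ is a $2T$-apex for $(x,I)$. The $E$-hulls from $x$ to the two ends of $I$ both contain $v$. By Lemma 2(b), the layer of $v$ has a $2E$-apex for $(x,I)$. By Lemma 2(d), it has a $4T$-apex $v'$ for $(u,I)$. Every contributing call $4T$-covers $v'$ relative to $p$, so there are at most $Q$ of them.

Thus every vertex is $E$-covered at most $Q^2$ times in total.

*Order.* For each side that is not inherited, consider the intervals cut out by the hulls $H_{5T}(\alpha_q(p))$ on that side's layer. This layer is inside every $p$, so each vertex lies in at most $Q$ intervals. Greedy coloring from left to right uses at most $Q$ colors and makes intervals of one color disjoint.

Partition $\mathcal A$ according to these one or two colors. Suppose that $p$ precedes $p'$ in the chain and both are in one part. Let $r\in\mathcal B_p$ and $r'\in\mathcal B_{p'}$. Then $\alpha_q(r)\le\alpha_q(r')$. On an inherited side this follows from the order of $\mathcal A$. On any other side it follows from (6), disjointness and Lemma 1(a).

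Each $\mathcal B_p$ is also a chain relative to $q$. So we have at most $Q^2$ chains, each covering every vertex at most $Q^2$ times. Apply Lemma 10 with $S=E$. ∎

### Telescoping the Precisions

Let $G(h)$ be the least number such that, for every call $q$, the set $\operatorname{Desc}(q,h)$ can be partitioned into at most $G(h)$ sheaves at level $E(h)$. Lemmas 8(b) and 10 give $G(h)\le\kappa^{O(1)}$ for a history of length one.

For a concatenation $h_1h_2$, first use Lemma 10 to bring the sheaves of both parts to level $\max(E(h_1),E(h_2))$. Number the sheaves below each intermediate call. Apply Lemma 11 to each sheaf of the first part and each number. This gives
$$G(h_1h_2)\le\kappa^{O(1)}\,G(h_1)\,G(h_2)\cdot4^{|\log E(h_1)-\log E(h_2)|}.\tag{7}$$

Let $V(h)=\sum_i|\log\varepsilon_{i+1}-\log\varepsilon_i|$, where $\varepsilon_1,\varepsilon_2,\dots$ are the precisions in $h$.

**Lemma 12.** $G(h)\le\kappa^{O(|h|)}\,4^{V(h)}$.

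*Proof.* Start with one block for each signature. The value of a block is the logarithm of its largest precision. Repeatedly take a block of smallest value and merge it, using (7), with its neighbor of smaller value. At an end of the sequence, use its only neighbor.

Suppose the two merged values differ by $\Delta$. The merge deletes the smaller one from the sequence of values. This lowers the total variation of the sequence by $2\Delta$ in the interior and by $\Delta$ at an end. Hence the differences paid in all $|h|-1$ merges sum to at most $V(h)$. ∎

### Proof of Theorem 2

Consider a history $h$ that occurs from the root. By (5), $\kappa^{O(|h|)}=N^{O(1)}$.

The logarithm of the precision falls only when the scale falls, and then by at most $4\log\kappa$. Its total fall is $O(\log N)$. Its range is also $O(\log N)$, so its total rise is $O(\log N)$. Therefore $V(h)=O(\log N)$, and Lemma 12 gives $G(h)=N^{O(1)}$.

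Fix a layer $\ell$. Every member of a sheaf that has $\ell$ inside covers some vertex of that layer. A sheaf therefore has at most $\kappa n$ such members.

We next count the histories of these calls. Every ancestor of such a call also has $\ell$ inside. If the ancestor has scale $j$, its cut layers are multiples of $\kappa^j$ between the two consecutive multiples of $\kappa^{j+1}$ that surround $\ell$. So there are $\kappa^{O(1)}$ possible marks. There are $O(\log N)$ possible precisions. By (5), there are $N^{O(1)}$ possible histories.

Summing over $\ell$, only $N^{O(1)}$ calls have a layer inside. All other calls are leaves, and each call has $N^{O(1)}$ children. The recursion tree thus has polynomial size. Lemma 7 completes the proof. ∎

## 6 Aligning Sequences

An *alignment grid* has vertices $(i,j)$ with $0\le i\le m_1$ and $0\le j\le m_2$, where $m_1,m_2\le m$. Its edges lead from $(i,j)$ to $(i,j+1)$, $(i+1,j)$ and $(i+1,j+1)$. They have integer weights in $[0,C]$, where $C\ge1$.

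### From Grids to Monge Graphs

Put $B=(2m+2)C$. Let $S_i(y)$ be the cost of walking along row $i$ from column 0 to column $y$. Define
$$R_i(x,y)=S_i(y)-S_i(x)+B\max(0,x-y).$$
This matrix is nonnegative. It is Monge because its last term is a convex function of $x-y$.

For $y-x\in\{0,1\}$, let $T_i(x,y)$ be the weight of the edge from $(i-1,x)$ to $(i,y)$. Otherwise put
$$T_i(x,y)=B\cdot\operatorname{dist}(y-x,\{0,1\}).$$
To see that $T_i$ is Monge, it suffices to check
$$T_i(x,y)+T_i(x+1,y+1)\le T_i(x,y+1)+T_i(x+1,y).$$
If $y-x\in\{0,1\}$, the left side is at most $2C$ and the right side is at least $B$. Otherwise the inequality follows from the convexity of the distance to $[0,1]$ and the nonnegativity of the edge weights.

The sequence $R_0,T_1,R_1,\dots,T_{m_1},R_{m_1}$ defines a Monge graph with $n,L=O(m)$ and $W=O(m^2C)$. An edge that does not represent a walk in the grid costs at least $B-C>2mC$. This exceeds the cost of every grid path. Hence the distance from column 0 of the first layer to column $m_2$ of the last layer equals the distance across the grid.

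The matrices are not stored, since each entry can be recomputed in logarithmic space from the grid weights. For $C=m^{O(1)}$, Theorem 2 computes the distance in polynomial time and polylogarithmic space. To output a shortest path, repeatedly take an outgoing edge whose weight plus the remaining distance is smallest. This needs $O(m)$ distance computations on subgrids.

### Proof of Theorem 1

For edit distance, horizontal and vertical edges cost 1. A diagonal edge costs 0 for equal symbols and 1 otherwise.

For longest common subsequence, raise the cost of unequal symbols to 2. The distance is then $m_1+m_2-2\,\mathrm{LCS}$, and the free edges of a shortest path spell a longest common subsequence.

A longest increasing subsequence is a longest common subsequence of the input and the sorted list of its distinct values. Any entry of that list can be found with a constant number of counters.

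For dynamic time warping of $a_0,\dots,a_{m_1}$ and $b_0,\dots,b_{m_2}$, give each edge entering $(i,j)$ the cost of matching $a_i$ with $b_j$. Add the cost of matching $a_0$ with $b_0$. ∎

## 7 Conclusions

We have shown that edit distance, longest common subsequence and longest increasing subsequence are in $\mathsf{SC}$. The same holds for distances in Monge graphs with polynomially bounded integer weights.

The proof uses the bound on the weights to limit the number of precisions, so it gives no polynomial time bound for weights with polynomially many bits. It also leaves open whether polynomial time is possible in $O(\log^2 m)$ space, and whether edit distance can be computed in logarithmic space.

## References

1. A. Aggarwal, M. Klawe, S. Moran, P. Shor and R. Wilber. Geometric applications of a matrix-searching algorithm. *Algorithmica* 2, 1987.
2. A. Apostolico, M. Atallah, L. Larmore and S. McFaddin. Efficient parallel algorithms for string editing and related problems. *SIAM J. Comput.* 19(5), 1990.
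3. G. Barnes, J. Buss, W. Ruzzo and B. Schieber. A sublinear space, polynomial time algorithm for directed s-t connectivity. *SIAM J. Comput.* 27(5), 1998.
4. P. Bille, G. M. Landau, R. Raman, K. Sadakane, S. R. Satti and O. Weimann. Random access to grammar-compressed strings and trees. *SIAM J. Comput.* 44(3), 2015. arXiv:1001.1565.
5. H. Carrillo and D. Lipman. The multiple sequence alignment problem in biology. *SIAM J. Appl. Math.* 48(5), 1988.
6. D. Chakraborty and R. Tewari. An $O(n^\epsilon)$ space and polynomial time algorithm for reachability in directed layered planar graphs. *ISAAC*, 2015.
7. K. Cheng, A. Farhadi, M. Hajiaghayi, Z. Jin, X. Li, A. Rubinstein, S. Seddighin and Y. Zheng. Streaming and small space approximation algorithms for edit distance and longest common subsequence. *ICALP*, 2021.
8. P. Chmel, A. Dudeja, M. Koucký, I. Mertz and N. Rajgopal. Frontier space-time algorithms using only full memory. arXiv:2602.21089, 2026.
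9. H. Gabow. Scaling algorithms for network problems. *J. Comput. Syst. Sci.* 31(2), 1985.
10. D. Hirschberg. A linear space algorithm for computing maximal common subsequences. *Commun. ACM* 18(6), 1975.
11. M. Kiyomi, T. Horiyama and Y. Otachi. Longest common subsequence in sublinear space. *Inf. Process. Lett.* 168, 2021.
12. M. Kiyomi, H. Ono, Y. Otachi, P. Schweitzer and J. Tarui. Space-efficient algorithms for longest increasing subsequence. *STACS*, 2018.
13. W. Savitch. Relationships between nondeterministic and deterministic tape complexities. *J. Comput. Syst. Sci.* 4(2), 1970.
14. M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. *J. ACM* 51(6), 2004.
15. R. Wagner and M. Fischer. The string-to-string correction problem. *J. ACM* 21(1), 1974.
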